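\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{On the converse theorem for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse theorem for every connected reductive group over a number field. Prescribe constant terms, and Fourier coefficients at the distinguished nilpotent orbits. These come from an automorphic function if and only if they satisfy one functional equation for each distinguished nilpotent orbit of each maximal Levi subgroup. We construct the other Fourier coefficients orbit by orbit, and show that no obstruction arises when the centralizer has rank at least two. For $GL_n$ the equations follow from twists of rank at most $n/2$.
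\end{abstract}

\maketitle

\section{Introduction}

This paper gives a criterion for automorphy that holds for every connected reductive group over a number field. The question arises from the way the Langlands--Shahidi method is applied. Heiermann and Kim \cite{HK} attach Langlands parameters to generic representations of split $GSpin$ groups by passing to $GL_{2n}$ through the transfer of Asgari and Shahidi \cite{AS}. That transfer, like the one for classical groups \cite{CKPSS}, rests on the converse theorem of Cogdell and Piatetski-Shapiro \cite{CPS1,CPS2}. Its target therefore has to be a general linear group.

The converse theorem for $GL_n$ uses the expansion of a cusp form in translates of its Whittaker function. Other groups have no such expansion in general. The classical converse theorems for them treat situations in which one parabolic subgroup is enough, such as orthogonal groups of rank one \cite{Ma} or holomorphic Siegel modular forms \cite{Im}.

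To state our result, let $G$ be a connected reductive group over a number field $F$. The \emph{rank} $\rk X$ of a rational nilpotent element $X$ is the corank of a minimal Levi subgroup over $F$ whose Lie algebra contains $X$. Elements of rank zero are \emph{distinguished}. Elements of rank one are those which are distinguished in a maximal Levi subgroup. An automorphic function has constant terms, and it has a Fourier coefficient at each distinguished $X$. We call a \emph{datum} any family of functions on $G(\A)$ with the same transformation and growth properties as these (Definition \ref{datum}). A cuspidal datum for $GL_n$ is simply a Whittaker function.

Let $X$ be a nilpotent element that is not distinguished, and let $z$ be a nonzero rational cocharacter of its reductive centralizer. Once the larger orbits have been treated, a datum determines a candidate $\varphi_X^z$ for the Fourier coefficient at $X$. It is obtained by a finite succession of convergent Fourier series and integrals over compact sets. When $\rk X=1$, the \emph{functional equation at $X$} is
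\[
\varphi_X^{z}=\varphi_X^{-z}.
\]
There is one such equation for each $G(F)$-orbit of rank one. For $G=GL_2$ and $X=0$ it is Hecke's condition that the Whittaker series be invariant under the Weyl element. Our main result is the following (Theorem \ref{main}).

\medskip
\noindent\textbf{Theorem A.} \emph{A datum comes from an automorphic function on $G(F)\backslash G(\A)$ if and only if it satisfies the functional equation at every nilpotent element of rank one. The automorphic function is then unique.}
\medskip

The theorem is proved by descending induction on the dimension of the orbit of $X$. The automorphic function itself appears at the last step, $X=0$. What has to be shown is that most orbits impose no condition (Theorem \ref{step}).

\medskip
\noindent\textbf{Theorem A$'$.} \emph{If $\rk X\ge2$, then $\varphi_X^z$ does not depend on $z$.}
\medskip

The reason is geometric. The gradings for which $X$ has degree $-1$ are parametrized, up to conjugacy, by the vector building of the centralizer of $X$. Far from the origin, the Fourier coefficient is prescribed by the constant terms. We transport it inwards along rays, and we show that neighbouring rays give compatible results. The value obtained at the origin can then depend only on a connected component of the punctured building. In rank at least two there is only one component.

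The uniqueness in Theorem A is known in substance. It is due to Gomez, Gourevitch and Sahi \cite{GGS} for cusp forms, and to Gourevitch, Gustafsson, Kleinschmidt, Persson and Sahi \cite{GGKPS} in general. We take from these papers the idea of deforming a grading along a line. Our relation between adjacent gradings is a global analogue of the ``descent and recovery'' of Waldspurger and DeBacker \cite{De}. The new part is existence, that is, the determination of all the relations that the coefficients must satisfy.

The case of $GL_n$ shows how much Theorem A contains. The theorem of \cite{CPS2} requires twists of rank at most $n-2$. Jacquet conjectured that rank at most $n/2$ is enough (see \cite{CPS2}), and the local analogue was proved by Chai \cite{Ch} and by Jacquet and Liu \cite{JL}. There are exactly $\lfloor n/2\rfloor$ orbits of rank one in $GL_n$, and the global statement follows in about a page. We include it as a test of the general theorem, and we claim no priority for this special case.

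\medskip
\noindent\textbf{Theorem B.} \emph{Let $\Pi$ be an irreducible admissible generic representation of $GL_n(\A)$, $n\geq3$, whose central character is trivial on $F^\times$ and whose Euler product converges absolutely in a half-plane. If $L(s,\Pi\times\tau)$ is nice for every cuspidal $\tau$ on $GL_m(\A)$ with $1\le m\le n/2$, then $\Pi$ is cuspidal automorphic.}
\medskip

Here \emph{nice} means that the completed $L$-function and its dual are entire, are bounded in vertical strips and satisfy the standard functional equation. At the other extreme, for small representations no equation remains.

\medskip
\noindent\textbf{Theorem C.} \emph{Let $\pi$ be an irreducible admissible representation of $G(\A)$. Suppose that, at one finite place $v$, the component $\pi_v$ has no generalized Whittaker functional for any $F$-rational nilpotent element of rank at most one. Then every compatible system of constant terms for $\pi$ comes from exactly one automorphic realization of $\pi$.}
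\medskip

\noindent\textbf{Remark.} We do not obtain a new case of functoriality. For a general group a datum includes coefficients at non-regular distinguished orbits, and these need not be Euler products. We derive our functional equations from those of $L$-functions only for $GL_n$. We also do not treat the variant in which a finite set of places is omitted.
\medskip

Section \ref{N} fixes notation. Section \ref{Pre} collects what we need about gradings, Fourier coefficients and heights. In Section \ref{CT} we carry out the induction step, first away from the origin of the building and then at the origin, and we prove Theorem A. Section \ref{App} contains Theorems B and C, and the list of the relevant orbits for $GSpin$ groups.

\section{Notation}\label{N}

Let $\A$ be the ring of adeles of $F$ and $\psi$ a nontrivial character of $F\backslash\A$. For a unipotent group $U$ we write $[U]=U(F)\backslash U(\A)$, with its invariant probability measure. Let $\g$ be the Lie algebra over $F$ of the derived group $G'$ of $G$, with a nondegenerate invariant symmetric form $\langle\ ,\ \rangle$. We write $\gamma X$ for the adjoint action, and $d(X)$ for the dimension of the orbit of $X$.

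A \emph{grading} is an element $S\in\g$ such that $\operatorname{ad}S$ is diagonalizable with eigenvalues in $\Q$. Equivalently, $S\in X_*(A)\otimes\Q$ for a split torus $A\subset G'$. We write $\g^S_r$ for the eigenspaces, and $\g^S_{>r}$, $\g^S_{\ge r}$ for their sums. Let $P_S=L_SU_S$ be the parabolic subgroup whose Levi factor $L_S$ is the centralizer of $S$ and whose unipotent radical is $U_S=\exp\g^S_{>0}$. Put $N_S=\exp\g^S_{\ge1}$.

A \emph{pair} $(S,X)$ consists of a grading $S$ and an element $X\in\g^S_{-1}$. Then $X$ is nilpotent, and $\psi_X(u)=\psi(\langle X,\log u\rangle)$ is a character of $[N_S]$.

We denote by $\|g\|$ a height on $G(\A)$ \cite[I.2.2]{MW}, and by $\|X\|$ the multiplicative Weil height of the coordinates of $X\in\g$. Let $\cM$ be the space of smooth functions $f$ on $G(\A)$ of uniform moderate growth. Thus $f$ is right invariant under a compact open subgroup of $G(\A_f)$, and there is $N$ such that $|Df(g)|\le C_D\|g\|^N$ for every left invariant differential operator $D$. An \emph{automorphic function} is a left $G(F)$-invariant element of $\cM$.

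\section{Preliminaries}\label{Pre}

\subsection{Gradings and nilpotent elements}

We recall the graded form of the theory of Jacobson, Morozov and Kostant (see \cite{CM,GGS}). For a pair $(S,X)$ there are $H\in\g^S_0$ and $E\in\g^S_1$ with
\[
[H,E]=E,\qquad [H,X]=-X,\qquad [E,X]=2H.
\]
For $X=0$ we take $E=H=0$. The triple can be chosen to commute with any given grading that commutes with $S$ and $X$. Two triples for $(S,X)$ are conjugate under the stabilizer $\Gamma_{S,X}$ of $X$ in $L_S(F)$.

Let $Z_X$ be the centralizer of the triple in $G$, and $\mathfrak z_X$ its centralizer in $\g$. The $F$-rank of $Z_X\cap G'$ is $\rk X$. The element $z=S-H$ is a grading in $\mathfrak z_X$, and the pair is called \emph{neutral} if $z=0$. The centralizer of $X$ is the semidirect product of $Z_X$ and a unipotent group on which $H$ has negative weights. On $\g^S_0$ the weights of $z$ are opposite to those of $H$. Hence
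\begin{equation}\label{stab}
\Gamma_{S,X}=(\Gamma_{S,X}\cap L_z)(\Gamma_{S,X}\cap U_z).
\end{equation}

Let $S$ and $S'$ be commuting gradings. We write $S\prec S'$ if no nonconstant eigenvalue of $(1-t)S+tS'$ takes one of the values $0,\pm1$ for $0<t\le1$. With $Z=S'-S$, we then have
\[
\g^{S'}_r=\g^S_r\cap\g^Z_0,\qquad
\g^{S'}_{>r}=\g^S_{>r}\oplus(\g^S_r\cap\g^Z_{>0})\qquad(r=0,\pm1).
\]
In particular $N_{S'}\subset N_S$, $L_{S'}\subset L_S$ and $U_{S'}=U_S(L_S\cap U_{S'})$. Put
\[
V(S,S')=\g^S_{-1}\cap\g^{S'}_{>-1}.
\]

\begin{lemma}\label{slice}
Let $S\prec S'$, $X\in\g^{S'}_{-1}$ and $Y\in V(S,S')$. Then either $d(X+Y)>d(X)$, or $X+Y=nX$ for some $n\in(L_S\cap U_{S'})(F)$ that depends polynomially on $Y$. The second case always holds if $(S,X)$ is neutral, or if $S'-S$ is a positive multiple of $S-H$.
\end{lemma}

\begin{proof}
Choose the triple to commute with $Z=S'-S$. Write $V=V(S,S')$ and $\mathfrak k=\ker\operatorname{ad}E$. The decomposition $\g=[\g,X]\oplus\mathfrak k$ gives
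\[
V=[\g^S_0\cap\g^Z_{>0},X]\oplus(V\cap\mathfrak k).
\]
Remove the first component of $Y$ by conjugation, one $Z$-weight at a time in increasing order. This gives $X+Y=n(X+Y')$ with $Y'\in V\cap\mathfrak k$, where $n$ and $Y'$ are polynomial in $Y$. Every point of the Slodowy slice $X+\mathfrak k$ other than $X$ has an orbit of larger dimension. This proves the first assertion.

The weights of $H$ on $\mathfrak k$ are nonnegative. So the weights of $S-H$ on $\g^S_{-1}\cap\mathfrak k$ are at most $-1$, and $V\cap\mathfrak k=0$ in the two cases named.
\end{proof}

We say that $S$ is \emph{deep in the direction} $Z$ if $Z$ is a nonzero grading that commutes with $S$ and $\g^Z_{>0}\subset\g^S_{>1}$. Then $P_S\subset P_Z$ and $U_Z\subset N_S$, and every $\psi_X$ is trivial on $U_Z$. Moreover $Z$ centralizes $\g^S_r$ for $|r|\le1$, so $Z\in\mathfrak z_X$ for every pair $(S,X)$. The grading of a neutral pair is never deep. Indeed, $\g^Z_{>0}$ would be a module over the triple, and so would contain a nonpositive weight of $H$.

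\subsection{Fourier coefficients}

For a smooth function $f$ on $N_S(F)\backslash G(\A)$ put
\[
f[S,X](g)=\int_{[N_S]}f(ug)\psi_X(u)^{-1}\,du .
\]
If $S\prec S'$ and $X\in\g^{S'}_{-1}$, then Fourier expansion on the abelian group $N_S/N_{S'}$ gives
\begin{equation}\label{refine}
f[S',X]=\sum_{Y\in V(S,S')}f[S,X+Y].
\end{equation}

A \emph{system of constant terms} is a family $\beta=(\beta_P)$ in $\cM$, indexed by the proper parabolic subgroups over $F$, with the following properties. The function $\beta_P$ is left invariant under the adelic points of the unipotent radical of $P$. We have $\beta_{\gamma P\gamma^{-1}}(\gamma g)=\beta_P(g)$ for $\gamma\in G(F)$. For $Q\subset P$, the constant term of $\beta_P$ along $Q$ is $\beta_Q$.

If $S$ is deep in the direction $Z$, put $\beta[S,X]=\beta_{P_Z}[S,X]$. This does not depend on $Z$. Indeed, if $Z'$ is another such direction, then so is $Z+Z'$, and $P_{Z+Z'}=P_Z\cap P_{Z'}$.

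A family $(\varphi_{S,X})$ of smooth functions, indexed by a set of pairs, is \emph{moderate} if its members are right invariant under one compact open subgroup of $G(\A_f)$, and if for each $S$ there is $N$ with
\[
|D\varphi_{S,X}(g)|\le C_{S,D}\,(\|X\|\,\|g\|)^N\qquad\text{for all }D,\ X,\ g.
\]
The Fourier coefficients of an automorphic function with constant terms $\beta$ form a moderate family with the following properties.
\begin{itemize}
\item[(C1)] $\varphi_{S,X}$ is left $U_S(F)$-invariant and transforms on the left by $\psi_X$ under $N_S(\A)$.
\item[(C2)] $\varphi_{\gamma S,\gamma X}(\gamma g)=\varphi_{S,X}(g)$ for $\gamma\in G(F)$.
\item[(C3)] $\varphi_{S',X}=\sum_{Y\in V(S,S')}\varphi_{S,X+Y}$ whenever $S\prec S'$.
\item[(C4)] $\varphi_{S,X}=\beta[S,X]$ whenever $S$ is deep.
\end{itemize}

\begin{definition}\label{datum}
A \emph{datum} consists of a system of constant terms $\beta$ and a moderate family that is indexed by the pairs with $X$ distinguished and satisfies (C1) and (C2). It is \emph{cuspidal} if $\beta=0$.

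Given $\beta$, a \emph{system of level $d$} is a moderate family that is indexed by all pairs with $d(X)\ge d$ and satisfies (C1)--(C4).
\end{definition}

Condition (C3) makes sense at level $d$ by Lemma \ref{slice}. If $X$ is distinguished, then $\mathfrak z_X$ contains no nonzero grading. So all pairs $(S,X)$ are neutral, and (C3) and (C4) impose nothing at $X$.

\subsection{Estimates}

The statements of this subsection serve only to ensure convergence.

\begin{lemma}\label{sum}
Fix $S$, and let $(f_X)$ be a moderate family indexed by a subset of $\g^S_{-1}$ and satisfying \textup{(C1)}. Then there is $N'$ such that $\sum_X|Df_X(g)|\le C_D\|g\|^{N'}$ for all $D$.
\end{lemma}

\begin{proof}
Let $K$ be a compact open subgroup that fixes the $f_X$. If $Df_X(g)\neq0$, then $\psi_X$ is trivial on $N_S(\A_f)\cap gKg^{-1}$. So $X\in q^{-1}\Lambda$, where $\Lambda$ is a fixed lattice and the integer $q$ is polynomially bounded in $\|g\|$. Now differentiate $k$ times on the left along $\g^S_1$, and convert these derivatives into right derivatives. With $c$ independent of $D$ and $k$, we get
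\[
|Df_X(g)|\le C_{D,k}(1+|X|_\infty)^{-k}\|g\|^{ck}(\|X\|\,\|g\|)^N .
\]
One sufficiently large $k$ gives the assertion for all $D$.
\end{proof}

We shall use three elementary facts.
\begin{itemize}
\item[(H1)] The gradings with eigenvalues in a given finite set form finitely many $G(F)$-classes.
\item[(H2)] Fix a grading $S_0$. Every conjugate $S$ of it equals $\gamma S_0$ for some $\gamma\in G(F)$ with $\|\gamma\|$ polynomially bounded in $\|S\|$. Indeed, $G\to G/L_{S_0}$ has sections over finitely many translates of the open set $U_{-S_0}U_{S_0}$ that cover the rational points.
\item[(H3)] Fix $S$. For a pair $(S,X)$ one can choose $H$ with $\|H\|$ polynomially bounded in $\|X\|$. Indeed, one may take $2H=[E',X]$, where $E'\in\g^S_1$ solves the linear equation $[[E',X],X]=-2X$.
\end{itemize}

We also need a small cocharacter in an isotropic centralizer. For this we use the effective reduction theory of Mohammadi, Salehi Golsefidy and Thilmany.

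\begin{theorem}[\cite{MST}]\label{MST}
For each $n$ there are $C$ and $\kappa$ with the following property. Let $D\subset SL_n$ be a connected semisimple $\Q$-subgroup and let $x\in D(\mathbb R)^0$. Then there is $\gamma\in D(\Q)\cap SL_n(\mathbb Z)$ with $|\gamma^{-1}x|\le C(\operatorname{ht}(D)\operatorname{ht}(x))^\kappa$. Here $\operatorname{ht}(D)$ is the height of the Lie algebra of $D$, and $\operatorname{ht}(x)^{-1}$ is the length of a shortest nonzero vector of $x^{-1}\mathbb Z^n$.
\end{theorem}

\begin{lemma}\label{small}
Fix a grading $H$. If $(H,X)$ is neutral and $\rk X\ge1$, then $\mathfrak z_X$ contains a nonzero grading whose eigenvalues lie in a fixed finite set and whose height is polynomially bounded in $\|X\|$.
\end{lemma}

\begin{proof}
Call an object small if its height is polynomially bounded in $\|X\|$. By linear algebra, $\mathfrak z_X$, its centre and its derived algebra have small bases.

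Suppose that the central torus $C$ of $(Z_X\cap G')^0$ is isotropic. Over $\overline F$ there are finitely many possibilities for $C$ together with its weights on $\g$, and the Galois group permutes these weights. So the sum of the conjugates of some member of a fixed basis of $X_*(C)$ is a nonzero grading $z$ with bounded integer eigenvalues. The elements of $\operatorname{Lie}C$ with such eigenvalues form a finite set, defined by small equations of bounded degree. Hence $z$ is small.

Otherwise the derived group $D$ of $Z_X^0$ is isotropic. It is enough to find a small nonzero nilpotent element of $\operatorname{Lie}D$, since we may then take its semisimple partner as in (H3). Restrict scalars to $\Q$. Fix a lattice $\Lambda\subset\g$ that is stable under the bracket, and identify $\Lambda_D=\Lambda\cap\operatorname{Lie}D$ with $\mathbb Z^n$ by a small basis.

The characteristic polynomial of $\operatorname{ad}B$ is integral for $B\in\Lambda$. So there is $c>0$, independent of $X$, such that $B$ is nilpotent if $|x^{-1}B|\le c$ for some $x\in D(\mathbb R)$. We take $c$ smaller than the minimum of $\Lambda$. Since $D$ is isotropic, some one-parameter subgroup contracts a nonzero vector of $\Lambda_D$. By continuity there is $x\in D(\mathbb R)^0$ for which the minimum of $x^{-1}\Lambda_D$ equals $c$. Let it be attained at $x^{-1}B$. Apply Theorem \ref{MST} to the image of $D$ in $SL(\Lambda_D)$. The element $\gamma^{-1}B=(\gamma^{-1}x)(x^{-1}B)$ is nonzero, nilpotent, integral and small.
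\end{proof}

\section{The converse theorem}\label{CT}

In Subsections \ref{nonneutral} and \ref{neutral} we fix $\beta$ and a system $(\varphi_{S,X})$ of level $d+1$, and we study its extensions to level $d$.

\subsection{Extension of Fourier coefficients: non-neutral case}\label{nonneutral}

Let $d(X)=d$ and $\rk X\ge1$. Fix a triple $(E,H,X)$ and a maximal split torus $A$ of $Z_X\cap G'$. Put $\mathfrak a=X_*(A)\otimes\Q$. For each $S$ in the affine space $H+\mathfrak a$ we have a pair $(S,X)$. By a \emph{ray} we mean a set $H+\Q_{>0}z$ with $0\ne z\in\mathfrak a$.

The eigenvalues of $S$ are affine functions on $H+\mathfrak a$. The hyperplanes on which a nonconstant eigenvalue equals $0$ or $\pm1$ divide this space into finitely many facets. We have $S\prec S'$ exactly when $S$ lies in the closure of the facet of $S'$. The facet of $S$ is unbounded exactly when $S$ is deep. To see this, note that a direction in which $S$ is deep centralizes $L_S$, and so lies in $\mathfrak a$ by the maximality of $A$.

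Let $\cF(S)$ be the space of $f\in\cM$ that satisfy (C1) for $(S,X)$ and are left $\Gamma_{S,X}$-invariant. It depends only on the facet of $S$. For $f\in\cF(S)$ and $X'\in\g^S_{-1}$ put
\[
f_{X'}(g)=\begin{cases}
f(\gamma^{-1}g)&\text{if }X'=\gamma X\text{ with }\gamma\in L_S(F),\\
\varphi_{S,X'}(g)&\text{if }d(X')>d.
\end{cases}
\]
For $S\prec S'$ define
\[
R_{S'S}f=\sum_{Y\in V(S,S')}f_{X+Y}.
\]
By Lemmas \ref{slice} and \ref{sum}, all the terms are defined and the sum lies in $\cM$. The set $X+V(S,S')$ is stable under $(L_S\cap U_{S'})(F)$ and under $\Gamma_{S',X}$. Therefore $R_{S'S}$ is an affine map from $\cF(S)$ to $\cF(S')$. It depends only on the two facets, and it is the identity if they coincide. Condition (C3) at $X$ now reads $\varphi_{S',X}=R_{S'S}\varphi_{S,X}$.

\begin{lemma}\label{R}
Let $S\prec S'\prec S''$ in $H+\mathfrak a$.
\begin{itemize}
\item[(a)] $R_{S'S}$ is injective, with left inverse $f'\mapsto f'[S,X]$.
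\item[(b)] $R_{S''S'}R_{S'S}=R_{S''S}$.
\item[(c)] If $S\neq H$ and $S'$ lies beyond $S$ on the ray through $S$, then $R_{S'S}$ is bijective.
\item[(d)] If $S$ is deep, then $R_{S'S}\,\beta[S,X]=\beta[S',X]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The terms of the sum transform under $N_S(\A)$ by distinct characters.

(b) We have $V(S,S'')=V(S,S')\oplus V(S',S'')$. So it suffices to prove, for $Y'\in V(S',S'')$, that
\[
(R_{S'S}f)_{X+Y'}=\sum_{Y\in V(S,S')}f_{X+Y'+Y}.
\]
If $d(X+Y')>d$, this is (C3) at level $d+1$. Otherwise $X+Y'=\gamma X$ with $\gamma\in L_{S'}(F)$. Such a $\gamma$ lies in $L_S(F)$ and preserves $V(S,S')$. The identity is then the definition of $R_{S'S}f$, translated by $\gamma$.

(c) Let $f'\in\cF(S')$ and put $f=f'[S,X]$. By \eqref{stab} we have $\Gamma_{S,X}\subset\Gamma_{S',X}U_{S'}(F)$, so $f\in\cF(S)$. By \eqref{refine},
\[
f'=f'[S',X]=\sum_{Y\in V(S,S')}f'[S,X+Y].
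\]
By Lemma \ref{slice}, every $X+Y$ equals $nX$ for some $n\in(L_S\cap U_{S'})(F)$. Since $f'$ is invariant under $n$, the corresponding term is $f(n^{-1}\,\cdot\,)$. Thus $f'=R_{S'S}f$.

(d) If $S$ is deep in the direction $Z$, then so is $S'$. Apply \eqref{refine} to $\beta_{P_Z}$. For the terms with $d(X+Y)>d$ use (C4) at level $d+1$, and for the others use $L_S\subset P_Z$.
\end{proof}

We now define $f_S\in\cF(S)$ for $S\ne H$. The facets cut each ray into finitely many points and open intervals. On the last interval, which is unbounded, put $f_S=\beta[S,X]$. Then move inwards. From an interval to its inner endpoint, apply the inverse of the bijection (c). From a point to the interval just inside it, apply $R$. These are the only values for which (C3) and (C4) can hold along the ray. They do not depend on the choice of $A$.

The next proposition is the main point of the paper.

\begin{proposition}\label{flat}
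If $S\prec S'$ in $H+\mathfrak a$ and the segment $[S,S']$ does not contain $H$, then $f_{S'}=R_{S'S}f_S$. Moreover $f_S=\beta[S,X]$ for every deep $S\in H+\mathfrak a$.
\end{proposition}

\begin{proof}
Call $S\prec S'$ \emph{compatible} if $f_{S'}=R_{S'S}f_S$. Parts (a) and (b) of Lemma \ref{R} give the following rule:
\begin{itemize}
\item[$(*)$] if $S\prec S'\prec S''$ and two of the three relations are compatible, then so is the third.
\end{itemize}
By construction, relations along one ray are compatible. So we may assume that $H,S,S'$ span a plane, and we work in the arrangement of lines induced on this plane.

Fix a ray $\rho$, and let $\rho'$ be a ray very close to it on a given side. All such rays $\rho'$ meet the same sequence of facets, so they carry the same sequence of values. Follow $\rho'$ inwards from infinity. It first crosses the lines that are parallel to $\rho$ on that side. The facets met during this part are unbounded, so by (a) and (d) the values on them are given by $\beta$. The last of these facets has the unbounded interval of $\rho$ in its closure. By (d), it is compatible with that interval.

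Suppose that an interval $I'$ of $\rho'$ is compatible with the interval $I$ of $\rho$ along which it runs. Let $p\neq H$ be the inner endpoint of $I$. Then $(*)$, applied to $p\prec I\prec I'$, shows that $I'$ is compatible with $p$. Next $\rho'$ crosses the lines through $p$ that are transverse to $\rho$. All the facets met here have $p$ in their closure, and consecutive ones are compatible with each other. By $(*)$, each of them in turn is compatible with $p$. The last one, $J'$, runs along the next interval $J$ of $\rho$. Applying $(*)$ to $p\prec J\prec J'$, we see that $J'$ is compatible with $J$. By induction, every point of $\rho$ is compatible with all sufficiently close points in any given direction.

Only finitely many rays pass through a vertex of the arrangement or have the direction of one of its lines, and they are all rational. The rays strictly between two consecutive ones meet the same sequence of facets, and so carry the same values. Subdivide $[S,S']$ at the exceptional rays and apply the previous paragraph at each point of subdivision. We find that $f$ is constant on $(S,S']$, with value $R_{S'S}f_S$.

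Finally, let $S$ be deep in the direction $Z$. Its facet does not contain $H$, so $f$ is constant on it. For large $t$ the segment from $H+tZ$ to $S+tZ$ meets only unbounded facets. At its first endpoint $f$ is given by $\beta$. By compatibility, (a) and (d), the same holds along the whole segment.
\end{proof}

For any non-neutral pair $(S,X)$ with $d(X)=d$, choose a triple and put $\varphi_{S,X}=f_S$. The construction commutes with conjugation by $G(F)$. Two triples are conjugate under $\Gamma_{S,X}$, and this group fixes $f_S$. So $\varphi_{S,X}$ is well defined and satisfies (C1) and (C2).

\subsection{Extension of Fourier coefficients: neutral case}\label{neutral}

Let $(H,X)$ be neutral with $d(X)=d$, and let $z\in\mathfrak z_X$ be a nonzero grading. Take $\varepsilon>0$ with $H\prec H+\varepsilon z$, and put
\begin{equation}\label{candidate}
\varphi_X^z=\varphi_{H+\varepsilon z,X}[H,X].
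\end{equation}
This function depends only on the ray of $z$. It satisfies (C1) for $(H,X)$, and it is left invariant under $(Z_X\cap U_z)(F)$. We also have
\begin{equation}\label{natural}
\varphi_X^{\gamma z}(\gamma g)=\varphi_X^z(g)\qquad(\gamma\in Z_X(F)).
\end{equation}

\begin{definition}\label{FE}
If $\rk X=1$, the \emph{functional equation at $X$} is the equality $\varphi_X^z=\varphi_X^{-z}$.
\end{definition}

Triples containing $X$ are conjugate, and so are the maximal split tori of $Z_X$. So this condition depends only on the $G(F)$-orbit of $X$.

\begin{theorem}\label{step}
If $\rk X\ge2$, or if $\rk X=1$ and the functional equation holds at $X$, then $\varphi_X^z$ is independent of $z$.

Prescribe a moderate family satisfying \textup{(C1)} and \textup{(C2)} at the distinguished $X$ with $d(X)=d$. Then the system of level $d+1$ extends to level $d$ with these values if and only if the functional equation holds at all $X$ with $d(X)=d$ and $\rk X=1$. The extension is unique.
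\end{theorem}

\begin{proof}
\emph{Independence of $z$.} Let $H\prec S\prec S'$ in $H+\mathfrak a$, with $H\notin[S,S']$. Put $f=\varphi_{S,X}$. By Proposition \ref{flat} we have $\varphi_{S',X}=\sum_Yf_{X+Y}$. The term $f_{X+Y}$ transforms by $\psi_{X+Y}$ under $N_S(\A)$, and $N_S\subset N_H$. So its coefficient $[H,X]$ vanishes unless $Y=0$. Hence $\varphi_X^{S'-H}=\varphi_X^{S-H}$.

It follows that $\varphi_X^z$ is constant along every segment in $\mathfrak a\setminus\{0\}$. If $\dim\mathfrak a\ge2$, it is therefore constant on $\mathfrak a\setminus\{0\}$. If $\dim\mathfrak a=1$, this constancy is the functional equation.

Now let $z$ and $z'$ be arbitrary. The parabolic subgroups of $Z_X^0$ that they define contain a common maximal split torus. So $uz$ and $u'z'$ lie in the same $\mathfrak a$, for suitable $u\in(Z_X\cap U_z)(F)$ and $u'\in(Z_X\cap U_{z'})(F)$. By \eqref{natural} and the invariance stated before it,
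\[
\varphi_X^z=\varphi_X^{uz}=\varphi_X^{u'z'}=\varphi_X^{z'}.
\]

\emph{Necessity and uniqueness.} An extension must take the values $f_S$ at non-neutral pairs. By Lemma \ref{R}(a), it must satisfy $\varphi_{H,X}=\varphi_X^z$ for every $z$.

\emph{Existence.} Assume the functional equations, and put $\varphi_{H,X}=\varphi_X^z$ when $\rk X\ge1$. By \eqref{natural} this function is invariant under $Z_X(F)=\Gamma_{H,X}$, so it lies in $\cF(H)$. Lemma \ref{slice} also covers neutral pairs. So the expansion in the proof of Lemma \ref{R}(c) gives $\varphi_{S',X}=R_{S'H}\varphi_{H,X}$ for all $H\prec S'$ in $H+\mathfrak a$. Together with Proposition \ref{flat}, this proves (C3) for all $S\prec S'$ in $H+\mathfrak a$. Any two gradings in an instance of (C3) at $X$ lie in such a space, since the triple can be chosen to commute with $S'-S$. Conditions (C1) and (C2) are clear, and (C4) is part of Proposition \ref{flat}.

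\emph{Moderate growth.} For a non-neutral pair let $\ell(S,X)$ be the number of facets met by the points $H+t(S-H)$ with $t\ge1$. This number is bounded, and it depends only on the joint eigenvalues of $S$ and $H$. We use induction on $\ell$. If $\ell=1$, then $S$ is deep and the estimate follows from that for $\beta$.

Fix $S$ and let $X$ vary with $\ell(S,X)=\ell>1$. Choose $H$ by (H3). Let $T=H+t(S-H)$ lie in the next facet outwards, with $t$ depending only on the joint eigenvalues. By (H1) and (H2) we have $T=\gamma T_0$, where $T_0$ lies in a finite set and $\|\gamma\|$ is polynomially bounded in $\|X\|$.

If $S\prec T$, then $\varphi_{S,X}=\varphi_{T,X}[S,X]$ is an integral over a fixed compact set. The estimate follows from (C2) and the induction hypothesis for $T_0$. If $T\prec S$, then
\[
\varphi_{S,X}(g)=\sum_{Y\in V(T,S)}\varphi_{T_0,\gamma^{-1}(X+Y)}(\gamma^{-1}g).
\]
Each pair on the right either has a larger orbit or is conjugate to $(T,X)$, and $\ell(T,X)=\ell-1$. So Lemma \ref{sum} for $T_0$ gives the estimate.

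For neutral pairs, choose $z$ by Lemma \ref{small} and put $T=H+\varepsilon z$, with $\varepsilon$ independent of $X$. By \eqref{candidate}, the argument of the case $S\prec T$ applies.
\end{proof}

\subsection{The main theorem}

Start with a datum. For large $d$ the empty family is a system of level $d$. Apply Theorem \ref{step} for decreasing $d$, using the values of the datum at the distinguished elements. We say that the datum \emph{satisfies the functional equations} if the equations of Definition \ref{FE} hold at every step.

\begin{theorem}\label{main}
Associate with an automorphic function its constant terms and its Fourier coefficients at the distinguished nilpotent elements. This is a bijection onto the set of data that satisfy the functional equations. It is linear and commutes with right translations and with left invariant differential operators. Cuspidal functions correspond to cuspidal data.
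\end{theorem}

\begin{proof}
The coefficients $\varphi[S,X]$ of an automorphic function $\varphi$ form a system of level $0$. By Theorem \ref{step}, its datum satisfies the functional equations and determines the whole system. In particular it determines $\varphi=\varphi[0,0]$.

Conversely, a datum that satisfies the functional equations extends to a system of level $0$. Put $\varphi=\varphi_{0,0}$. It is automorphic by (C2). We claim that $\varphi[S,X]=\varphi_{S,X}$ for all pairs.

Fix $S$. Let $0=t_0<t_1<\cdots$ consist of $0$ and the values $t>0$ for which $tS$ has the eigenvalue $1$. Suppose that the claim holds for $(t_iS,0)$, and let $t_i<t<t_{i+1}$. Then $V(t_iS,tS)=0$, so (C3) and \eqref{refine} give the claim for $(tS,0)$. This is the only pair with grading $tS$. The same argument applies beyond the last $t_i$. Next, $V(t_{i+1}S,tS)$ is all of $\g^{t_{i+1}S}_{-1}$. Hence
\[
\sum_X\varphi[t_{i+1}S,X]=\varphi[tS,0]=\varphi_{tS,0}=\sum_X\varphi_{t_{i+1}S,X}.
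\]
By the uniqueness of Fourier coefficients, the claim holds for every pair with grading $t_{i+1}S$. This proves the claim by induction.

So $\varphi$ has the prescribed distinguished coefficients. For $Z\ne0$ and large $t$, its constant term along $P_Z$ is $\varphi[tZ,0]=\varphi_{tZ,0}=\beta_{P_Z}$. The remaining assertions are clear from the definition of the map.
\end{proof}

In particular, the automorphic realizations of a representation $\pi$ correspond to the equivariant maps from $\pi$ to the space of data that satisfy the functional equations.

\section{Applications}\label{App}

\subsection{General linear groups}

Let $G=GL_n$, with the trace form. We write gradings as endomorphisms of $F^n$ modulo scalars. An element with $k$ Jordan blocks has rank $k-1$. Let $P$ be the stabilizer of the hyperplane $\langle e_1,\dots,e_{n-1}\rangle$, and $Q$ the stabilizer of the line $Fe_1$. Let $\Pi$ be as in Theorem B. For $W$ in its Whittaker model put
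\[
\Phi(g)=\sum_\gamma W(\operatorname{diag}(\gamma,1)g),\qquad
\Phi'(g)=\sum_\gamma W(\operatorname{diag}(1,\gamma)g),
\]
where $\gamma$ runs over $GL_{n-1}(F)$ modulo upper triangular unipotent matrices on the left. We use the following standard facts.

\begin{proposition}[\cite{CPS1,CPS2}, \cite{Co}]\label{CPS}
\textup{(a)} The function $W$ lies in $\cM$. The functions $\Phi$ and $\Phi'$ are smooth, and they are left invariant under $P(F)$ and $Q(F)$ respectively. Both have Whittaker coefficient $W$, and their constant terms along all proper standard parabolic subgroups vanish.

\textup{(b)} Let $1\le m\le n-2$, and let $Y_m$ be the unipotent radical of the standard parabolic subgroup of type $(m+1,1,\dots,1)$. If $L(s,\Pi\times\tau)$ is nice for all cuspidal $\tau$ of rank at most $m$, then for all $g$
\[
\int_{[Y_m]}(\Phi-\Phi')(yg)\,\psi(y_{1,m+2}+y_{m+2,m+3}+\dots+y_{n-1,n})^{-1}\,dy=0.
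\]
\end{proposition}

Part (b) is the inversion of the Rankin--Selberg integrals. We have conjugated its usual form by a cyclic permutation in $GL_{m+1}(F)\subset P(F)$.

\begin{proof}[Proof of Theorem B]
The pairs with $X$ regular form one $G(F)$-orbit, and their stabilizer is the centre. So $W$ defines a cuspidal datum. By Theorem \ref{main}, it suffices to check the functional equations. We check the one at an element $X$ of Jordan type $(n-m,m)$, with $1\le m\le n/2$, assuming that the system of level $d(X)+1$ has been constructed.

\emph{Step 1: the two candidates.} We claim that $\varphi_{S,X'}=\Phi[S,X']$ whenever $d(X')>d(X)$ and $P_S\subset P$. The inclusion means that the lowest eigenvalue of $S$ on $F^n$ is simple and that the other eigenspaces span the hyperplane defining $P$. We use descending induction on $d(X')$.

If $X'$ is regular, the pair is $P(F)$-conjugate to the standard one, and the claim follows from Proposition \ref{CPS}(a). Otherwise, decompose $F^n$ into $S$-graded Jordan blocks of $X'$. Let $Z$ be $-1$ on the block that contains the lowest eigenvector, and $0$ on the others. Then $P_{S+tZ}\subset P$ for all $t\ge0$. Along this half-line both families satisfy (C3), both are equivariant under $L_{S+tZ}(F)$, and both vanish for large $t$. They agree at larger orbits by induction. Moving inwards and using Lemma \ref{slice}, we find that they agree at $t=0$. This proves the claim.

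Now put $J=\langle e_1,e_{m+2},\dots,e_n\rangle$ and $M=\langle e_2,\dots,e_{m+1}\rangle$. Take $X=X_J+X_M$, where each summand shifts the listed basis one step to the right. Let $H$ be the diagonal neutral element, and let $z$ be $-1$ on $J$ and $0$ on $M$. Since $\dim J\ge\dim M$, we have $P_{H+tz}\subset P$ for $t>0$. The same argument along this ray gives $\varphi_{H+tz,X}=\Phi[H+tz,X]$. Exchanging lowest and highest eigenvalues gives the analogue for $-z$, $Q$ and $\Phi'$. Hence
\[
\varphi_X^{z}=\Phi[H,X],\qquad\varphi_X^{-z}=\Phi'[H,X].
\]

\emph{Step 2: they are equal.} Put $\Delta=\Phi-\Phi'$. It is left invariant under $(P\cap Q)(F)$. Normalize $H$ by $He_1=0$, so that all its eigenvalues are nonpositive. For $0\le t\le1$ let $S_t$ be $H$ on $J$ and $tH$ on $M$. The vector $e_1$ has maximal weight for $S_t$ and $e_n$ has minimal weight. So $N_{S_t}\subset P\cap Q$, and $\Delta[S_t,X_J]$ is defined. It vanishes for $t=0$ by Proposition \ref{CPS}(b).

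Let $t<t'\le1$ with $S_t\prec S_{t'}$. The eigenvalue of $S_t$ increases with $t$ only on part of $\operatorname{Hom}(M,J)$ and on the part of $\operatorname{End}M$ of positive $H$-weight. So every $Y\in V(S_t,S_{t'})$ lies in $\operatorname{Hom}(M,J)$. Its image has weights at most $-1$. Hence $Y=X_JB$ with $B\in\operatorname{Hom}(M,J)$ of degree $0$, and
\[
X_J+Y=(1+B)^{-1}X_J(1+B).
\]
Since $t<1$, the weight of $e_n$ does not occur in $M$. Therefore $1+B\in(P\cap Q)(F)$. By \eqref{refine}, the vanishing of $\Delta[S_t,X_J]$ implies that of $\Delta[S_{t'},X_J]$.

By the uniqueness of Fourier coefficients in \eqref{refine}, vanishing on an open interval of values of $t$ implies vanishing at its right endpoint. After finitely many steps we get $\Delta[S_t,X_J]=0$ for all $t<1$. For $t$ close to $1$ we have $H\prec S_t$ and $X_M\in V(H,S_t)$. So $\Delta[H,X]$ is one of the Fourier coefficients of $\Delta[S_t,X_J]$, and it vanishes.

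Thus every $W$ is the Whittaker coefficient of a unique cuspidal automorphic function. The resulting map is injective and equivariant, so it embeds $\Pi$ in the space of cusp forms.
\end{proof}

\subsection{Small representations}

The hypothesis of Theorem C means that
\[
\operatorname{Hom}_{N_H(F_v)}(\pi_v,\psi_X)=0
\]
for every neutral pair $(H,X)$ over $F$ with $\rk X\le1$. It holds, for example, when $\pi_v$ is a minimal representation of a split group of type $E_6$, $E_7$ or $E_8$. A compatible system of constant terms for $\pi$ is an equivariant linear map $\xi\mapsto\beta(\xi)$ from $\pi$ to the space of systems of constant terms.

\begin{proof}[Proof of Theorem C]
Consider an equivariant linear map from $\pi$ to the functions that satisfy (C1) for such a pair $(H,X)$. Evaluation at any $g$ with $g_v=1$ is an $(N_H(F_v),\psi_X)$-equivariant functional, so it vanishes. By equivariance the map is zero.

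This shows first that the distinguished coefficients of any automorphic realization of $\pi$ vanish, which gives uniqueness. Conversely, complete $\beta(\xi)$ to a datum by taking all distinguished coefficients to be zero. At each step of the construction, $\xi\mapsto\varphi_X^z-\varphi_X^{-z}$ is a map of the above kind when $\rk X=1$. So the functional equations hold, and Theorem \ref{main} gives the realization.
\end{proof}

\subsection{$GSpin$ groups}

Let $G=GSpin(V)$ for a quadratic space $V$ over $F$. A triple decomposes $V$ as $\bigoplus_kV_k\otimes F^k$, where $F^k$ is the irreducible $\mathfrak{sl}_2$-module of dimension $k$. The space $V_k$ is quadratic for odd $k$ and symplectic for even $k$. The algebra $\mathfrak z_X$ is the product of the Lie algebras of their isometry groups. So $\rk X$ is the sum of the Witt indices of the $V_k$.

A cuspidal datum therefore has one coefficient for each orbit with no even blocks and with all $V_k$ anisotropic. The functional equations are of two kinds. In the first, there are no even blocks, one $V_k$ has Witt index one, and the others are anisotropic. In the second, there is exactly one pair of even blocks, and all the $V_k$ with $k$ odd are anisotropic.

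\begin{example}
For split $GSpin_5\cong GSp_4$, a cuspidal datum consists of a Whittaker function and of coefficients at the orbits of type $(3,1,1)$ with $V_1$ anisotropic. There are exactly two functional equations. One is at the split orbit of type $(3,1,1)$, and it involves only the Whittaker function. The other is at the orbit of type $(2,2,1)$. By Theorem \ref{main}, these two equations characterize all cuspidal automorphic functions, generic or not.
\end{example}

\begin{thebibliography}{99}

\bibitem{AS} M. Asgari and F. Shahidi, \emph{Generic transfer for general spin groups}, Duke Math. J. \textbf{132} (2006).

\bibitem{Ch} J. Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{Co} J. W. Cogdell, \emph{$L$-functions and converse theorems for $GL_n$}, in: Automorphic forms and applications, IAS/Park City Math. Ser. \textbf{12}, Amer. Math. Soc., 2007.

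\bibitem{CKPSS} J. W. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES \textbf{99} (2004).

\bibitem{CPS1} J. W. Cogdell and I. Piatetski-Shapiro, \emph{Converse theorems for $GL_n$}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem{CPS2} J. W. Cogdell and I. Piatetski-Shapiro, \emph{Converse theorems for $GL_n$, II}, J. Reine Angew. Math. \textbf{507} (1999).

\bibitem{CM} D. Collingwood and W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem{De} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem{GGS} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier \textbf{71} (2021).

\bibitem{GGKPS} D. Gourevitch, H. Gustafsson, A. Kleinschmidt, D. Persson and S. Sahi, \emph{A reduction principle for Fourier coefficients of automorphic forms}, Math. Z. \textbf{300} (2022).

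\bibitem{HK} V. Heiermann and Y. Kim, \emph{On the generic local Langlands correspondence for $GSpin$ groups}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{Im} K. Imai, \emph{Generalization of Hecke's correspondence to Siegel modular forms}, Amer. J. Math. \textbf{102} (1980).

\bibitem{JL} H. Jacquet and B. Liu, \emph{On the local converse theorem for $p$-adic $GL_n$}, Amer. J. Math. \textbf{140} (2018).

\bibitem{Ma} H. Maass, \emph{Automorphe Funktionen von mehreren Ver\"anderlichen und Dirichletsche Reihen}, Abh. Math. Sem. Univ. Hamburg \textbf{16} (1949).

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. \textbf{113}, Cambridge Univ. Press, 1995.

\bibitem{MST} A. Mohammadi, A. Salehi Golsefidy and F. Thilmany, \emph{Diameter of homogeneous spaces: an effective account}, Math. Ann. \textbf{385} (2023).

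\end{thebibliography}

\end{document}
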